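\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[portrait,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Unimodality of the Speed on a Galton-Watson Tree with Leaves]{The Speed of a Biased Walk on a Poisson or Binomial Galton-Watson Tree is a Unimodal Function of the Bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K37; 60J80; 60G50}
\keywords{Random walk in random environment, Galton-Watson tree, percolation, speed, unimodality.}

\begin{abstract}
On a supercritical Galton-Watson tree with leaves, the speed of a biased random walk vanishes both for small and for large values of the bias, and it is conjectured to be unimodal in between. We prove this conjecture for every offspring law that is a sum of independent Bernoulli and Poisson variables. This includes the Poisson tree of any mean larger than one, and percolation on a regular tree of any degree at any supercritical density. In all these cases the speed has exactly one critical point in the ballistic range, and the optimal bias points away from the root.
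\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}

Let $GW(P)$ be a Galton-Watson tree whose offspring variable $Z$ has law $P$, generating function $f$ and mean $m\in(1,\infty)$. Let $q$ be the extinction probability. For $\beta>0$, the $\beta$-biased random walk $(X_n)_{n\geq0}$ starts at the root, from which it always moves to a uniformly chosen child. From any other vertex with $k$ children, it moves to the parent with probability $1/(1+\beta k)$ and to each child with probability $\beta/(1+\beta k)$. Write $|x|$ for the generation of a vertex $x$. On non-extinction, the walk is transient exactly when $\beta>1/m$, see \cite{Lyons}. Transience does not guarantee a positive speed.

\begin{theorem*}[\cite{LPP}]
Almost surely on non-extinction, $|X_n|/n$ converges to a constant $v(\beta,P)$. This constant is positive if and only if $1/m<\beta<\beta_c$, where $\beta_c:=1/f'(q)$.
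\end{theorem*}

The statement above is for trees with leaves, that is $P\{0\}>0$. Without leaves the speed is positive for all $\beta>1/m$, and Lyons, Pemantle and Peres asked whether it increases with $\beta$. This was proved for large $\beta$ by Ben Arous, Fribergh and Sidoravicius \cite{BFS}. The range of $\beta$ was enlarged by A\"{i}d\'{e}kon and in \cite{SWX}, see also \cite{MK}, and Schwarzfischer \cite{Schwarzfischer} covered all $\beta$ when $Z\geq4$. Mehrdad, Sen and Zhu \cite{MSZ}, whose paper was the starting point of ours, showed that for large $\beta$ the speed on leafless trees is also monotonic in the offspring law.

With leaves, a strong bias holds the walk in the finite bushes of the tree, and the speed cannot be monotonic. The expected picture goes back to the physics literature on percolation \cite{BarmaDhar}: the speed rises to a single maximum and then falls to zero. For Galton-Watson trees this is the unimodality conjecture, see \cite[Section 3]{BF}. Differentiability of the speed was studied in \cite{BT}, but to our knowledge unimodality has not been proved for any offspring law with leaves. The speed is given by the following formula, which involves a distribution that is not known explicitly.

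\begin{theorem*}[\cite{Aidekon}]
Let $1/m<\beta<\beta_c$ and $\lambda=1/\beta$. Attach a parent to the root of $GW(P)$, not conditioned on survival. Let $\tilde Y_0,\tilde Y_1,\ldots$ be i.i.d. copies, independent of $Z$, of the quenched probability that the walk started at the root never visits this parent. Then
\begin{equation}\label{aidekon}
v(\beta,P)=E\left[\frac{(Z-\lambda)\tilde Y_0}{\lambda-1+\sum_{i=0}^Z\tilde Y_i}\right]\Big/\,
E\left[\frac{(Z+\lambda)\tilde Y_0}{\lambda-1+\sum_{i=0}^Z\tilde Y_i}\right],
\end{equation}
where the integrands are zero when $\tilde Y_0=0$.
\end{theorem*}

In this paper we prove the unimodality conjecture for a class of laws that contains all supercritical Poisson and binomial laws. Section \ref{MainResults} states the results. Section \ref{BackboneSection} expresses the speed in terms of the backbone of the tree and studies how the escape probability depends on the bias. Section \ref{ProofSection} contains the proofs of the results.

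\subsection{Main Results}\label{MainResults}

From now on $P\{0\}>0$ and $1<m<\infty$. We use the following condition.
\begin{equation}\label{condition}
\text{For each $k\geq0$ with $f^{(k+1)}\not\equiv0$, $\ f^{(k)}/f^{(k+1)}$ is nondecreasing and concave on $[q,1]$.}\tag{C}
\end{equation}

\begin{theorem}\label{MainThm}
Assume \eqref{condition}. Then $v(\cdot,P)$ is continuously differentiable on $(1/m,\beta_c)$, and there is $\beta_\ast\in(1,\beta_c)$ such that
\[
\partial_\beta v(\beta,P)>0\ \text{ for }\ 1/m<\beta<\beta_\ast,
\qquad
\partial_\beta v(\beta,P)<0\ \text{ for }\ \beta_\ast<\beta<\beta_c.
\]
\end{theorem}

\begin{corollary}\label{examples}
The conclusion of Theorem \ref{MainThm} holds whenever $Z$ is a finite or countable sum of independent Bernoulli and Poisson variables. In particular, the speed is unimodal on the Poisson Galton-Watson tree for every $m>1$, and on the infinite percolation cluster of the $d$-ary tree for every $d\geq2$ and every $p\in(1/d,1)$.
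\end{corollary}

We treat the two sides of the simple random walk $\beta=1$ by different arguments. Theorem \ref{MainThm} is a consequence of the next two results.

\begin{theorem}\label{InwardThm}
If $f''/f'$ is nonincreasing and convex on $[q,1]$, then $\partial_\beta v(\beta,P)>0$ for all $\beta\in(1/m,1]$.
\end{theorem}

\begin{theorem}\label{OutwardThm}
Under \eqref{condition}, the function
\begin{equation}\label{defU}
U(\beta):=\left(1-\frac{\beta}{\beta_c}\right)\frac{1-v(\beta,P)}{2v(\beta,P)}
\end{equation}
has a strictly positive second derivative on $(1,\beta_c)$.
\end{theorem}

\begin{remark}
These results are not perturbative: $m$ may be arbitrarily close to $1$, and $q$ may take any value in $(0,1)$. We do not prove the conjecture for arbitrary offspring laws. For example, geometric laws do not satisfy \eqref{condition}.
\end{remark}

\section{Escape Probabilities on the Backbone}\label{BackboneSection}

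Put $\lambda=1/\beta$, $\theta=1-\lambda$, $\mu=f'(q)=1/\beta_c$ and $r=q/(1-q)$. On non-extinction, the vertices with infinitely many descendants form the backbone. This is a leafless Galton-Watson tree \cite[Section 5.7]{LP} whose offspring variable $K$ has generating function
\[
g(x)=\sum_{k\geq1}g_kx^k=\frac{f(q+(1-q)x)-q}{1-q},\qquad g_1=\mu,\quad g'(1)=m.
\]
For $0<\lambda<m$, let $Y>0$ be the quenched probability that the walk on the backbone never visits the parent attached to the root. Finite bushes do not affect this probability. Hence $\tilde Y_0$ vanishes with probability $q$ and otherwise has the law of $Y$.

If $F$ is a function of the backbone, $F_i$ denotes its value on the subtree of the $i$th child of the root. We extend $(F_i)$ to an infinite i.i.d. sequence independent of $K$. Let
\[
S_k=Y_1+\cdots+Y_k,\qquad S=S_K,\qquad N=\lambda+S,\qquad MF=\frac{\lambda}{N^2}\sum_{i=1}^KF_i.
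\]
Then $Y=S/N=1-\lambda/N$. Iterating this recursion from $Y^{(0)}=1$ gives the probability $Y^{(n)}$ of reaching generation $n$ before the parent of the root, and $Y^{(n)}\downarrow Y$. By induction, $Y$ is nonincreasing in $\lambda$, $Y\geq\theta$ and $N\geq1$. Since the backbone is not a single ray, $Y>\theta$ almost surely. The recursion $1/Y=1+\lambda/S$ and the inequality $1/S_k\leq k^{-2}\sum_{i\leq k}1/Y_i$ give, again by induction,
\begin{equation}\label{resistance}
E[1/Y]\leq\frac1{1-\lambda E[1/K]}\qquad\text{whenever }\lambda E[1/K]<1.
\end{equation}

Let $\varphi(s)=E[e^{-sY}]$, let $s(x)$, $0<x\leq1$, be the inverse function of $\varphi$, and put $w(x)=e^{\theta s(x)}$. Define
\begin{equation}\label{defh}
h_k:=E\left[\frac{S_k}{S_k-\theta}\right]=k\int_0^\infty e^{\theta s}|\varphi'|\varphi^{k-1}\,ds=k\int_0^1x^{k-1}w\,dx,
\end{equation}
\[
A:=\int_0^1gw\,dx=\sum_{k\geq1}\frac{g_kh_{k+1}}{k+1},\qquad
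B:=\int_0^1xg'w\,dx=\sum_{k\geq1}\frac{kg_kh_{k+1}}{k+1},\qquad
H:=\sum_{k\geq2}g_kh_k.
\]
Note that $\lambda Y/(Y-\theta)=S/(S-\theta)$. Iterating this identity down to the first vertex with at least two children, we get for $\lambda>\mu$
\begin{equation}\label{constraint}
h_1=\frac{H}{\lambda-\mu},\qquad \int_0^1g'w\,dx=\lambda h_1.
\end{equation}
The computation in \eqref{defh} also gives
\[
E\left[\frac{\tilde Y_0}{\tilde Y_0+\cdots+\tilde Y_n-\theta}\right]=(1-q)\int_0^1(q+(1-q)x)^nw\,dx.
\]
Averaging over $n=Z$, with and without a factor $Z$, yields $(1-q)^2\int(r+x)g'w\,dx$ and $(1-q)^2\int(r+g)w\,dx$ respectively. So for $\mu<\lambda<m$, formula \eqref{aidekon} becomes
\begin{equation}\label{speed}
\kappa:=\frac{1+v}{1-v}=\frac{r\lambda h_1+B}{\lambda(rh_1+A)},
\qquad\text{or equivalently}\qquad
\frac{1-v}{2v}=\frac{rh_1+A}{\beta B-A}.
\end{equation}

The first lemma justifies differentiation. Related arguments appear in \cite{SWX} and \cite{Schwarzfischer}. Identity \eqref{invariance} in its proof is the invariance of the measure found by Lin \cite{Lin} and Rousselin \cite{Rousselin}.

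\begin{lemma}\label{regularity}
(i) Every point of $(0,m)$ has a neighborhood on which $Y$ is almost surely $C^1$ in $\lambda$ and $\sup|\partial_\lambda Y|$ is integrable. Moreover
\begin{equation}\label{seriesD}
D:=-\partial_\lambda Y=\sum_{j\geq0}M^j(S/N^2).
\end{equation}
(ii) On compact subsets of $(0,1)$, $Y$ is $C^2$ and its first two derivatives are bounded by a constant times $Y$. Also $\theta D\leq Y$.\\
(iii) The functions $h_k$, $k\geq2$, are $C^1$ on $(0,m)$ and $C^2$ on $(0,1)$, and these derivatives are $O(k)$ locally uniformly in $\lambda$. Consequently $h_1$ and $v$ are $C^1$ on $(\mu,m)$ and $C^2$ on $(\mu,1)$.
\end{lemma}

\begin{proof}
(i) Let $(\hat Y,\hat S,\hat N)$ be an independent copy of $(Y,S,N)$. Let $W$ be the average over this copy of
\[
\frac{\hat YN}{N-1+\hat Y}=\frac{\hat SN}{N\hat N-\lambda}=\frac{\hat S}{\hat S+Y-\theta}.
\]
The first expression and $N\geq1$ show that $E[Y]\leq W\leq1$. For $F\geq0$, exchangeability of $\hat Y,Y_2,\ldots,Y_k$ gives
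\begin{equation}\label{invariance}
E\Big[\frac WN\sum_{i\leq K}F_i\Big]=\sum_kkg_kE\Big[\frac{F_1\hat Y}{\hat Y+S_k-\theta}\Big]=E\Big[\frac{F\hat S}{\hat S+Y-\theta}\Big]=E[WF].
\end{equation}
Fix $k\geq2$ with $g_k>0$ and put $\epsilon=kg_kE[Y]^2/(m+k)^2$. Since $\lambda/N^2=1/N-S/N^2$, we obtain $E[W\,MF]\leq(1-\epsilon)E[WF]$ for integrable $F\geq0$. Thus $E[M^j1]\leq(1-\epsilon)^j/E[Y]$, and $\epsilon$ is bounded below on compact subsets of $(0,m)$.

Differentiating the recursion shows that $-\partial_\lambda Y^{(n)}$ is the sum of the first $n$ terms of \eqref{seriesD}, with all escape probabilities replaced by those for the tree cut at generation $n$. For $\lambda\in[\lambda_1,\lambda_2]$, the value of $N$ at any vertex of the cut tree is at least $\lambda_1/\lambda_2$ times its value in the full tree at $\lambda_2$. Since $S/N^2\leq1$, the series is dominated termwise by $\sum_j(\lambda_2/\lambda_1)^{2j}M^j1$, with $M$ taken at $\lambda_2$. This is integrable if the interval is short. Hence $Y$ is almost surely Lipschitz, the series \eqref{seriesD} is continuous in $\lambda$, and dominated convergence identifies it with $-\partial_\lambda Y$.

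(ii) Differentiate $NY=S$ exactly $j$ times. This gives $\partial_\lambda^jY=M\partial_\lambda^jY$ plus terms that are $O(Y)$ once the derivatives of lower order are $O(Y)$. Also $MY=\lambda Y/N\leq\lambda Y$. Applying this to the recursion for $Y^{(n)}$, induction on $j$ and $n$ gives $|\partial^j_\lambda Y^{(n)}|\leq CY^{(n)}$ for $j\leq3$, and we can pass to the limit by the Arzel\`a-Ascoli theorem. Finally, \eqref{seriesD} gives $D\leq\sum_j\lambda^jY=Y/\theta$.

(iii) Let $\Delta_k=D_1+\cdots+D_k$. Then
\begin{equation}\label{firstder}
-\partial_\lambda\frac{S_k}{S_k-\theta}=\frac{S_k-\theta\Delta_k}{(S_k-\theta)^2}.
\end{equation}
For $\lambda<1$ and $k\geq2$ we have $S_k-\theta\geq S_k/2$, and (ii) applies. For $\lambda>1$, \eqref{firstder} is at most $(1+\Delta_k)/|\theta|$. Near $\lambda=1$, it lies between $0$ and $(4+\Delta_k)/S_k$. We bound $D_i/S_k$ by $D_i/Y_j$ for some $j\neq i$, and use (i), independence and \eqref{resistance}. The last assertion follows from \eqref{constraint} and \eqref{speed}.
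\end{proof}

We will often use Chebyshev's association inequality in the following form: reweighting a probability measure on $\mathbb R$ by a nondecreasing density does not decrease the mean of a nondecreasing function. The next lemma is the common input to Theorems \ref{InwardThm} and \ref{OutwardThm}. For $F\geq0$ define
\[
\eta_F(s):=\frac{E[Fe^{-sY}]}{E[Ye^{-sY}]},\qquad s\geq0.
\]

\begin{lemma}\label{ratio}
Let $G=c_0+c_1S$ with constants $c_0,c_1\geq0$, and let $F=\sum_{j\geq0}M^j(G/N^2)$. Then $\eta_F$ is nondecreasing. In particular, $\eta_D$ is nondecreasing.
\end{lemma}

\begin{proof}
By induction on the partial sums, it suffices to show that if $F\geq0$ is integrable and $\eta_F$ is nondecreasing, then so is $\eta_{\tilde F}$, where $\tilde F=G/N^2+MF$. Let $E_y$ be the expectation reweighted by $Se^{-yS}$. By independence of the subtrees,
\[
\frac{E[N^2\tilde Fe^{-yN}]}{E[N^2Ye^{-yN}]}=\frac{E_y[G/S]+\lambda\eta_F(y)}{E_y[N]}.
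\]
On the right, the numerator is nondecreasing in $y$ and the denominator is nonincreasing. Since $N^{-j-2}=\int_0^\infty y^{j+1}e^{-yN}dy/(j+1)!$, the ratio $E[\tilde FN^{-j}]/E[YN^{-j}]$ is the mean of this nondecreasing function under the weight $y^{j+1}E[N^2Ye^{-yN}]\,dy$. It is therefore nondecreasing in $j$. Since $e^{-sY}=e^{-s}\sum_j(\lambda s)^jN^{-j}/j!$, the number $\eta_{\tilde F}(s)$ is in turn the mean of these ratios under the weights $(\lambda s)^jE[YN^{-j}]/j!$. Hence it is nondecreasing in $s$.
\end{proof}

\section{Proofs}\label{ProofSection}

For $\beta\leq1$, we write the derivative of the speed as an integral over $[0,1]$ and determine its sign from the shape of the integrand. For $\beta>1$, we bound the first two derivatives of $h_k$ by the mean resistance $E[1/Y]$ of the backbone. The first part needs the following real-variable inequality.

\begin{lemma}\label{skew}
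Let $\pi$ be a positive, continuous, nondecreasing probability density on $(0,1]$ with distribution function $\Pi$. Let $J\geq0$ be bounded and nondecreasing, and let $x_1<1$ satisfy $\Pi(x_1)\geq1/2$. If $\int_0^1(x-x_1)J\pi\,dx\leq0$, then $\int_0^1(x-x_1)J\,\Pi(1-\Pi)\,dx\leq0$.
\end{lemma}

\begin{proof}
Let $x(p)$ be the inverse of $\Pi$, which is concave. Put
\[
p_1=\Pi(x_1),\quad z(p)=p-p_1,\quad u(p)=\frac{x(p)-x_1}{x'(p_1)},\quad k=\frac{1-p_1}3-\frac{(1-p_1)^2}6,
\]
and $\Phi=u\cdot\big(p(1-p)u'-k\big)$. We claim that $\int_a^1\Phi\,dp\leq0$ for every $a\in[0,1]$. Since $J$ is nonnegative and nondecreasing, the claim gives
\[
\int_0^1 J(x(p))\,uu'\,p(1-p)\,dp\leq k\int_0^1 J(x(p))\,u\,dp\leq0,
\]
which is the assertion of the lemma.

Let $[a,b]$ be either $[p_1,1]$ or an interval $[a,p_1]$ with $a<p_1$. Concavity implies that $u/z$ is positive and nonincreasing, and that $uu'\leq u$ and $uu'\leq zu'$. Thus $2uu'\leq(zu)'$, and integration by parts gives
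\[
\int_a^b\Phi\,dp\leq\int_{[a,b]}\frac uz\,d\nu,\qquad
\nu:=-\tfrac12z(a)^2a(1-a)\,\delta_a+z\big(z\cdot(p-\tfrac12)-k\big)\,dp.
\]
Because $p_1\geq1/2$, in both cases $\nu$ is nonpositive to the left of some point and nonnegative to its right. The last integral is therefore at most a positive multiple of
\[
\nu([a,b])=\int_a^bz\cdot\big(p(1-p)-k\big)\,dp.
\]
For $[p_1,1]$ this is zero by the choice of $k$. For $[0,p_1]$ it equals $\frac12p_1^2(k-p_1/3+p_1^2/6)\leq0$. On $[0,p_1]$ the integrand changes sign once, from positive to negative, so the integral over every $[a,p_1]$ is nonpositive too. This proves the claim for $a\leq p_1$. On $[p_1,1]$ the function $p(1-p)u'$ is nonincreasing, so $\Phi$ can only change sign from positive to negative. The claim for $a>p_1$ thus follows from the case $a=p_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{InwardThm}]
Here $1\leq\lambda<m$, so the probability density $\pi=w/h_1$ is nondecreasing. Let $\Pi$ be its distribution function and let $\langle\cdot\rangle$ denote the mean under $\pi$. By \eqref{firstder} and $X^{-2}=\int_0^\infty se^{-sX}ds$,
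\[
-\partial_\lambda h_k=k\int_0^1x^{k-1}\xi w\,dx,\qquad \xi:=s\big(1+(\lambda-1)\eta_D(s)\big)\ \text{ at }s=s(x).
\]
This also holds for $k=1$. For $\lambda>1$ it follows by dominated convergence, and for $\lambda=1$ by monotone convergence of the right difference quotients. Put $\Theta(x)=\int_0^x(\xi-\langle\xi\rangle)\pi$. For $F=g$, $g'$ or $xg'$, we get
\[
\partial_\lambda\langle F\rangle=-\langle F\cdot(\xi-\langle\xi\rangle)\rangle=\int_0^1F'\Theta\,dx.
\]
By \eqref{constraint}, $\langle g'\rangle=\lambda$, and so $\int g''\Theta\,dx=1$. Put $x_0=\langle xg'\rangle/\lambda$. Formula \eqref{speed} reads $\kappa\lambda(r+\langle g\rangle)=r\lambda+\langle xg'\rangle$. Differentiating it and using $\kappa(r+\langle g\rangle)=r+x_0$, we obtain
\begin{equation}\label{kappader}
\lambda(r+\langle g\rangle)\,\partial_\lambda\kappa=\int_0^1\big[(x-x_0)g''-(\kappa\lambda-1)g'\big]\Theta\,dx.
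\end{equation}
We must show that this is negative.

First we show that
\begin{equation}\label{shape}
\frac{\Theta}{\Pi(1-\Pi)}\quad\text{is nonnegative and nonincreasing.}
\end{equation}
The function $p(s)=\Pi(\varphi(s))=h_1^{-1}E[Y(Y-\theta)^{-1}e^{-s(Y-\theta)}]$ is log-convex and $p(0)=1$. Hence $s/L$ is nondecreasing in $s$, where $L=-\log p$. By Lemma \ref{ratio}, so is $\xi/L$. As a function of $p$, $\xi$ is therefore a positive mixture of the functions $L1_{p<a}$, $0<a\leq1$. Since $\Theta$ is linear in $\xi$, it suffices to consider one of these functions. Its mean is $e=a(1-\log a)$. The ratio in \eqref{shape} equals $e/p$ for $p\geq a$ and $(L+1-e)/(1-p)$ for $p<a$. In the second range $e\geq p(1+L)$, and the derivative of the ratio has the sign of
\[
L+2-1/p-e\leq(1-p)(L+1-1/p)\leq0.
\]
This proves \eqref{shape}.

The function $\psi=g''/g'$ is positive on $(0,1)$, nonincreasing and convex. In particular
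\begin{equation}\label{psi}
(x-x_0)g''\leq\psi(x_0)(x-x_0)g'.
\end{equation}
Put $x_1=x_0+(\lambda-1)/\psi(x_0)$. Since $\kappa>1$ and $\Theta\not\equiv0$, the right side of \eqref{kappader} is strictly smaller than $\psi(x_0)\int(x-x_1)g'\Theta\,dx$. If $x_1\geq1$, we are done. Otherwise, by \eqref{shape}, it suffices to prove that $\int(x-x_1)g'\Pi(1-\Pi)\,dx\leq0$. We have $\langle(x-x_1)g'\rangle=\lambda(x_0-x_1)\leq0$. So Lemma \ref{skew} finishes the proof, provided that $x_1$ is at least the median $c$ of $\pi$.

To check this, we may assume $c>x_0$. Let $F=(x-c)g'$. On $[0,c]$, $\pi$ is a mixture of uniform laws on intervals $[y,c]$, and the average of $F'$ over such an interval is $g'(y)\geq g'(0)$. On $[c,1]$, $\pi$ is a mixture of uniform laws on intervals $[y,1]$. There $F$ is convex, so the average of $F'$ is at least $F(1)/(1-c)=g'(1)$. Convexity of $g'$ now gives
\[
\langle F'\rangle\geq\frac{g'(0)+g'(1)}2\geq\int_0^1g'\,dx=1.
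\]
On the other hand, $\langle(x-x_0)g''\rangle\leq0$ by \eqref{psi}, and $\langle g''\rangle\geq\lambda\psi(x_0)$ by Jensen's inequality. Hence $\langle F'\rangle\leq\lambda-(c-x_0)\psi(x_0)$. The two bounds give $x_1\geq c$.
\end{proof}

We turn to Theorem \ref{OutwardThm}. Until its proof is complete, assume \eqref{condition} and $\mu<\lambda<1$. A dot denotes the derivative in $\tau=\log\beta$, so that $\dot\theta=\lambda$. Put
\[
I_k=E\Big[\frac1{S_k-\theta}\Big],\qquad \alpha_k=\frac{\dot h_k}{h_k},\qquad\omega_k=-\frac{\ddot h_k}{h_k},
\]
and note that $h_k=1+\theta I_k$. At a given $\lambda$, and for a number $\gamma$ with $0<\gamma\leq1-E[1/K]$, let
\[
R=\frac1{\theta+\lambda\gamma},\qquad T=\theta R\in(0,1).
\]
These are constants used in estimates and will never be differentiated. By \eqref{resistance}, $E[1/Y]\leq R$. We also have
\begin{equation}\label{identities}
\lambda\gamma R=1-T,\qquad\gamma R=1-T+\gamma T\leq1,\qquad\frac{R-1}{1-T}=\frac{1-\gamma}\gamma.
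\end{equation}

\begin{lemma}\label{hbounds}
The sequence $(kI_k)_{k\geq1}$ is log-convex, and the following hold for $k\geq2$.\\
(i) $I_k\leq R/(k-T)$.\\
(ii) $\omega_k\geq(k-2)\alpha_k^2$ and $\alpha_k\leq R/k$.\\
(iii) There is $y_k\geq0$ such that $\alpha_k=I_k(1-T+Ty_k)$ and
\[
\omega_k\leq\alpha_k\Big[1+\frac{1-\gamma}\gamma(2-T)-2Ry_k-2\alpha_k\Big].
\]
\end{lemma}

\begin{proof}
With $\ell=-\log\varphi(s)$ we have $kI_k=\int_0^\infty ke^{-k\ell}\,e^{\theta s}\frac{ds}{d\ell}\,d\ell$. The function $e^{\theta s}\,ds/d\ell$ is positive and nondecreasing, since $\varphi$ is log-convex. After an integration by parts, $kI_k$ is thus the Laplace transform at $k$ of a positive measure, and so it is log-convex.

(i) The variable $\theta/(S_k-\theta)$ is an increasing function of the numbers $x_i=\theta/Y_i\in(0,1]$. It is concave in each of them separately, being of the form $x_i/(1+cx_i)$ with $c\geq0$. Jensen's inequality, applied to one variable at a time, gives $\theta I_k\leq T/(k-T)$.

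(ii) By Thomson's principle \cite[Chapter 2]{LP},
\begin{equation}\label{thomson}
\frac1Y=\min\sum_{n\geq0}\lambda^ne_n.
\end{equation}
The minimum is over nonnegative unit flows from the root to infinity, and $e_n$ is the sum of the squared flows through the vertices of generation $n$. Here $1=e_0\geq e_1\geq\cdots$. Hence $1-\theta/Y=\max\sum_{n\geq1}e^{-n\tau}(e_{n-1}-e_n)$ is log-convex in $\tau\in(0,\infty)$. Write it as $e^{-\Lambda}$ with $\Lambda\geq0$ concave. Then $\theta/(Y-\theta/2)=2\tanh(\Lambda/2)$ is concave in $\tau$.

The map $(t_i)\mapsto(\sum 1/t_i)^{-1}$ is concave and increasing, so $\Xi=\theta/(S_k-k\theta/2)$ is concave in $\tau$ as well. Now $F=\theta/(S_k-\theta)$ equals $\Xi/(1+c\,\Xi)$ with $c=(k-2)/2$. Therefore
\[
\ddot F\leq-\frac{2c\,\dot\Xi^2}{(1+c\,\Xi)^3}\leq-(k-2)\dot F^2.
\]
Taking expectations and using $h_k\geq1$ gives the first bound. Since $h_k-1$ is nonnegative and concave on $(0,\infty)$, we have $\dot h_k\leq(h_k-1)/\tau\leq I_k$. By (i), $\alpha_k\leq I_k/(1+\theta I_k)\leq R/k$.

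(iii) Let $F$ and $G$ be as in Lemma \ref{ratio} and put $\bar\eta_F=E[F/Y^2]/E[1/Y]$, which is finite because $F=O(Y)$. It is the mean of $\eta_F$ under the weight $s|\varphi'(s)|\,ds$. The function $e^{cs}\varphi^{k-1}$ is nonincreasing if $c=0$ and $k\geq1$, and also if $c=\theta$ and $k\geq2$. In these cases Lemma \ref{ratio} gives
\begin{equation}\label{compare}
E\Big[\frac{F_1+\cdots+F_k}{(S_k-c)^2}\Big]=k\int_0^\infty\eta_F\,e^{cs}\varphi^{k-1}s|\varphi'|\,ds\leq\bar\eta_F\,E\Big[\frac{S_k}{(S_k-c)^2}\Big].
\end{equation}
Take expectations in $F/Y^2=(G+\lambda\sum_{i\leq K}F_i)/S^2$. Using \eqref{compare} with $c=0$ and $\lambda E[1/S]=E[1/Y]-1$, we get
\begin{equation}\label{etabar}
\bar\eta_F\leq E[G/S^2].
\end{equation}
In particular $\lambda\bar\eta_D\leq R-1$.

Let $V=\partial_\lambda^2Y$ and $\Delta=\Delta_K$. Differentiating $D=(S+\lambda\Delta)/N^2$ gives
\[
V=MV+\frac{2(S+\lambda\Delta)(1-\Delta)}{N^3}\leq MV+\frac1{2\lambda N},
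\]
because $(S+\lambda\Delta)+\lambda(1-\Delta)=N$. As $M^jV\to0$, we have $V\leq\bar V$, where $\bar V$ is the function $F$ of Lemma \ref{ratio} for $G=N/(2\lambda)$. The optimal flow in \eqref{thomson} gives an upper bound for $1/Y$ at nearby values of $\lambda$, with equality at $\lambda$. So the derivatives agree, and $\lambda D/Y^2=\sum_nn\lambda^ne_n$. Any sequence $a_n\in[0,1]$ satisfies $(\sum a_n)^2\leq\sum a_n+2\sum na_n$. Hence $\lambda N/S^2=Y^{-2}-Y^{-1}\leq2\lambda D/Y^2$, and \eqref{etabar} yields
\[
\lambda^2\bar\eta_{\bar V}\leq\lambda E[D/Y^2]\leq R(R-1).
\]

Let primes denote derivatives in $\theta$. Put $X=S_k-\theta$, $j=E[X'/X^2]/I_k$ and $n_k=E[S_k/X^2]$. Then $n_k\geq I_k+\theta I_k^2=I_kh_k$. By \eqref{firstder} and \eqref{compare},
\begin{equation}\label{alphalower}
\alpha_k=\frac{\lambda h_k'}{h_k}\geq\big(\lambda-\theta(R-1)\big)\frac{n_k}{h_k}=(1-T)\frac{n_k}{h_k}\geq(1-T)I_k.
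\end{equation}
This defines $y_k\geq0$. The identity $h_k'=I_k(1-\theta j)$ then gives $\lambda j=R-1-Ry_k-\alpha_k$. By the Cauchy-Schwarz inequality, $E[X'^2/X^3]\geq j^2I_k$, and so
\[
-h_k''=2E\Big[\frac{X'}{X^2}\Big]-2\theta E\Big[\frac{X'^2}{X^3}\Big]+\theta E\Big[\frac{V_1+\cdots+V_k}{X^2}\Big]\leq2jh_k'+\theta\bar\eta_{\bar V}n_k.
\]
Since $\omega_k=\alpha_k-\lambda^2h_k''/h_k$, \eqref{alphalower} gives $\omega_k\leq\alpha_k[1+2\lambda j+T(R-1)/(1-T)]$. By \eqref{identities}, this is the stated bound.
\end{proof}

Next we draw the consequences of \eqref{condition}. Put $g_0=r$, and for $k\geq0$ with $g_k>0$ let
\[
\chi_k=\frac{(k+1)g_{k+1}}{g_k}=(1-q)\frac{f^{(k+1)}(q)}{f^{(k)}(q)}.
\]
If $G=f^{(k)}/f^{(k+1)}$, direct differentiation gives
\begin{equation}\label{chi}
\chi_k-\chi_{k+1}=(1-q)\frac{G'(q)}{G(q)}\geq0,\qquad
\chi_k-2\chi_{k+1}+\chi_{k+2}=-(1-q)\frac{G''(q)}{1-G'(q)}\geq0,
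\end{equation}
whenever the terms are defined. Here $1-G'=f^{(k)}f^{(k+2)}/(f^{(k+1)})^2$ is positive at $q$ when $\chi_{k+2}$ is defined. Introduce the probability distribution
\[
Q(k)=\frac{g_kh_{k+1}}{(k+1)A},\quad k\geq1,\qquad\text{with mean}\quad\rho=\frac BA>1,
\]
and put $\delta=1-1/\rho$. We write $E_Q$ for the mean over $k$ under $Q$.

\begin{lemma}\label{Qlemma}
Every convex function has mean under $Q$ at most its mean under the geometric law $(1-\delta)\delta^{k-1}$, $k\geq1$. Moreover $Q(1)\leq1-\delta$ and $1-E[1/K]\geq3\delta/4$. If $\rho\leq2$, then $1-\mu\geq4\delta/3$.
\end{lemma}

\begin{proof}
The function $xw(x)=E[e^{-s(x)(Y-\theta)}]$ is nondecreasing. So for $k\geq2$ we have $\int x^kw\,dx\geq\frac{k-1}k\int x^{k-1}w\,dx$, that is,
\[
\frac{h_{k+1}}{h_k}\geq\frac{k^2-1}{k^2}\geq\frac{k+1}{k+2}.
\]
Since $h_{k+2}\leq h_{k+1}$, the sequence $(h_{k+1}/(k+1)!)_{k\geq1}$ is log-concave. By \eqref{chi}, so is $k!\,g_k$, and hence so is $Q$. The set where $Q$ exceeds the geometric law is therefore an interval. Subtract from the convex function an affine function so that the difference is nonpositive on this interval and nonnegative outside it. As the two laws have the same mean, the first assertion follows. Applied to $(2-k)_+$, it gives $Q(1)\leq1-\delta=1/\rho$.

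Since $1/h_{k+1}$ is nondecreasing, $K$ stochastically dominates the law $(k+1)Q(k)/(\rho+1)$. Using $E_Q[1/k]\leq(1+1/\rho)/2$, we obtain
\[
1-E[1/K]\geq\frac{\rho-E_Q[1/k]}{\rho+1}\geq\delta\,\frac{2\rho+1}{2\rho+2},\qquad
1-\mu\geq1-\frac{2}{\rho(\rho+1)}=\delta\,\frac{\rho+2}{\rho+1}.\qedhere
\]
\end{proof}

The numerical part of the argument is contained in the next lemma.

\begin{lemma}\label{numerical}
Let $0<T<1$, $c=(4-T)/3$, $0<b\leq1/(2-T)$ and $y\geq0$. Suppose that $a:=b(1-T+Ty)\leq1/2$. Put
\[
z=2(1-T)^2b,\qquad\Gamma=a\big[c(2-T)+(1-T)(3-2cy)\big].
\]
If $T\geq1/2$, then $\Gamma\leq4/3$. If $T\leq1/2$, then $\Gamma-z^2-\frac49z^3-\frac4{27}z^4\leq7/5$.
\end{lemma}

\begin{proof}
Let $T\geq1/2$ and $x=1/2-a\geq0$. The bound on $b$ gives $Ty\geq T/2-(2-T)x$, and so $y\geq1/2-3x$. Hence
\[
\Gamma\leq a\big[c+3(1-T)+6c(1-T)x\big]\leq(\tfrac12-x)(\tfrac83+\tfrac72x)\leq\tfrac43.
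\]

Let $T\leq1/2$. Expanding the definition of $\Gamma$,
\[
\Gamma=\frac{17}6z+\frac{bT(1-T)(2+T)}3+by\big[\Lambda-2cT(1-T)y\big],\qquad\Lambda:=\frac{-8+35T-27T^2+3T^3}3.
\]
The second term is at most $T/3$. Next,
\[
13(T-\tfrac14)-3\Lambda\geq4.75-22T+25.5T^2>0,
\]
the discriminant being $484-484.5$. So the third term is nonpositive for $T\leq1/4$. For $1/4\leq T\leq1/2$, maximizing over $y$ bounds it by
\[
\frac{3\,(13/3)^2(T-1/4)^2}{8T(1-T)(2-T)(4-T)}\leq5.8\,(T-\tfrac14)^2.
\]
Here we used that $T(1-T)(2-T)(4-T)$ is log-concave and exceeds $1.23$ at both endpoints.

The polynomial $p(z)=\frac{17}6z-z^2-\frac49z^3-\frac4{27}z^4$ satisfies $p(0.8)<1.3385$, $0<p'(0.8)<0.077$ and $p''\leq-2$ on $[0,1]$. Thus $p\leq1.34$ on $[0,1]$, and $p$ increases on $[0,0.8]$. Taylor expansion at $0.8$ gives
\[
p(0.8-x)\leq1.34-2.635x^2+0.92x^3\leq1.34-2.2x^2,\qquad0\leq x\leq7/15.
\]
Since $z\leq2(1-T)^2/(2-T)\leq1-4T/3$, it follows that $p(z)\leq1.34-3.9(T-0.15)_+^2$. The quantity to be bounded is therefore at most
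\[
1.34+T/3-3.9(T-0.15)_+^2+5.8(T-0.25)_+^2.
\]
On $[0,1/4]$ this is at most $1.39+1/(36\cdot3.9)<1.4$. On $[1/4,1/2]$ it is convex, and at $T=1/2$ it is less than $1.392$.
\end{proof}

We can now prove the main estimate.

\begin{lemma}\label{key}
Let $(\zeta_k)$ be a nondecreasing concave sequence on $\{k\geq0:g_k>0\}$, not depending on $\lambda$, with $\zeta_0=0<\zeta_1$. Then $\zeta:=E_Q[\zeta_k]$ satisfies
\begin{equation}\label{keyineq}
(\rho-\lambda)(\ddot\zeta+\dot\zeta)<2(\rho+\dot\rho)(\zeta+\dot\zeta).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$. By Lemma \ref{Qlemma}, we may use Lemma \ref{hbounds} with $\gamma=3\delta/4$. Put
\[
\sigma=1-\lambda/\rho=\theta+\lambda\delta\in(0,1),\qquad c=\sigma R=(4-T)/3,
\]
where the last equality follows from \eqref{identities}. We will find numbers $u_1$ and $u_2$, the same for all sequences $(\zeta_k)$ as in the statement, such that
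\begin{equation}\label{goal}
-\dot\zeta/\zeta\leq u_1,\qquad\ddot\zeta/\zeta\leq u_2,\qquad2u_1+\sigma\leq2,\qquad\Sigma:=\sigma u_2+(3-\sigma)u_1<\frac{15}8.
\end{equation}
This suffices. Indeed, the choice $\zeta_k=k$ gives $-\dot\rho/\rho\leq u_1$. With $u=-\dot\zeta/\zeta\leq u_1<1$, we then get
\[
2\Big(1+\frac{\dot\rho}\rho\Big)(1-u)+\sigma u\geq2(1-u_1)^2+\sigma u_1\geq\frac{15}8-(3-\sigma)u_1>\sigma\frac{\ddot\zeta}\zeta.
\]
The first inequality uses $2u_1+\sigma\leq2$, and the second is $2(u_1-1/4)^2\geq0$. Multiplying by $\rho\zeta$ gives \eqref{keyineq}.

Let $x_k=1-\zeta_k/\zeta$ and $\bar\alpha=E_Q[\alpha_{k+1}]$. Differentiating $\sum_k(\zeta_k-\zeta)g_kh_{k+1}/(k+1)=0$ twice gives
\begin{equation}\label{zetader}
-\dot\zeta/\zeta=E_Q[x_k\alpha_{k+1}],\qquad\ddot\zeta/\zeta=E_Q[x_k(\omega_{k+1}+2\bar\alpha\alpha_{k+1})].
\end{equation}
Termwise differentiation is allowed by Lemma \ref{regularity}, since $K$ has all moments by \eqref{chi}. As $\zeta_k/k$ is nonincreasing, the centered sequence $k/\rho-\zeta_k/\zeta$ is first nonpositive and then nonnegative. Hence
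\begin{equation}\label{reduction}
E_Q[x_ke_k]\leq E_Q[(1-k/\rho)e_k]\qquad\text{for every bounded nonincreasing sequence }(e_k).
\end{equation}

\emph{Case 1: $\rho\geq7/4$.} Let $n=\lfloor\rho\rfloor$. Applying \eqref{reduction} to $e_k=1_{x_k>0}$ and then Lemma \ref{Qlemma}, we get
\[
E_Q[(x_k)_+]\leq E_Q[(1-k/\rho)_+]\leq n\delta^n(1-\delta)\leq\tfrac47\delta.
\]
For the last step, $n\delta^{n-1}(1-\delta)$ equals $1/\rho$ if $n=1$, and is at most $(1-1/n)^{n-1}\leq1/2$ if $n\geq2$. Put $C=1+(1-\gamma)(2-T)/\gamma$, so that $C\geq R$ by \eqref{identities}. For $k\geq2$, Lemma \ref{hbounds} gives $0\leq\alpha_k\leq R/2$ and
\[
0\leq\omega_k+2\bar\alpha\alpha_k\leq\alpha_k(C+R-2\alpha_k)\leq CR/2.
\]
So we can take $u_1=\frac27\delta R=\frac8{21}\gamma R<\frac12$ and $u_2=Cu_1$. Since $\gamma\geq9/28$,
\[
\Sigma=\frac8{21}\big[3\gamma R+c(1-\gamma)(2-T)\big]\leq\frac8{21}\Big(3+\frac83\cdot\frac{19}{28}\Big)=\frac{808}{441}<\frac{15}8.
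\]

\emph{Case 2: $\rho<7/4$.} Let $b=I_2/R$, $y=y_2$ and $a=\alpha_2/R$. By Lemma \ref{hbounds}, these satisfy the assumptions of Lemma \ref{numerical}. Let $z\leq1$ and $\Gamma$ be as defined there. We first show that $\alpha_{k+1}\geq R\ell_k$ for $k\geq2$, where
\[
\ell_k:=\frac{z^k}{(1-T)(k+1)}\ \text{ if }T\leq\tfrac12,\qquad\ell_k:=0\ \text{ if }T>\tfrac12.
\]
Only $T\leq1/2$ needs proof. Put $d=(1-\mu)R$. By Lemma \ref{Qlemma}, $d\geq\frac{16}9\gamma R\geq\frac74(1-T)$. By \eqref{constraint}, $(1-\mu-\theta)I_1=1+\sum_{k\geq2}g_kI_k$. Using $I_k\leq2R/(k(2-T))$ and $\sum_{k\geq2}g_k/k\leq1-\mu-\gamma$, we get
\[
\frac{I_1}R\leq\frac{2d+T}{(2-T)(d-T)}\leq\frac{14-10T}{(2-T)(7-11T)}\leq\frac1{(1-T)^2}.
\]
The last inequality is equivalent to $T(1-2T)(9-5T)\geq0$. Thus $2I_2/I_1\geq z$, and log-convexity gives $(k+1)I_{k+1}\geq2I_2z^{k-1}$. Together with \eqref{alphalower}, this proves $\alpha_{k+1}\geq R\ell_k$. Lemma \ref{hbounds}(ii) then gives $\omega_{k+1}\geq R^2\ell_k^2$. Note that $(\ell_k)$ is nonincreasing and $\ell_2\leq2a/3$.

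Since $\alpha_{k+1}\leq R/3$ for $k\geq2$ and $1-Q(1)\leq\rho-1$, we have
\[
\bar\alpha\leq Ra_\ast,\qquad a_\ast:=a+(\rho-1)(\tfrac13-a)_+.
\]
By Jensen's inequality $\zeta\leq\zeta_2$, so $x_k\leq0$ for $k\geq2$. Define the sequences $e=R(a,\ell_2,\ell_3,\ldots)$ and $\tilde e=(\omega_2,R^2\ell_2^2,R^2\ell_3^2,\ldots)$. Both $x_k$ and $e_k$ are nonincreasing, so $E_Q[x_ke_k]\geq0$. Hence \eqref{zetader} gives
\[
-\dot\zeta/\zeta\leq E_Q[x_ke_k],\qquad\ddot\zeta/\zeta\leq E_Q[x_k(\tilde e_k+2Ra_\ast e_k)].
\]
The sequence $\tilde e+2Ra_\ast e$ is nonincreasing, because $\omega_2\geq0$ and $2a_\ast(a-\ell_2)\geq2a^2/3\geq\ell_2^2$. Let $\ell$ be the mean of $\ell_k$ under the probability weights
\begin{equation}\label{weights}
\frac{(k-\rho)Q(k)}{(\rho-1)Q(1)},\qquad k\geq2.
\end{equation}
By \eqref{reduction} and Jensen's inequality, the first two bounds in \eqref{goal} hold with
\[
u_1=\delta Q(1)R(a-\ell),\qquad u_2=\delta Q(1)\big[\omega_2-R^2\ell^2+2R^2a_\ast(a-\ell)\big].
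\]
We have $u_1\leq\delta(1-\delta)R/2\leq\min\{R/8,2/3\}$ and $\sigma\leq\min\{1,4/(3R)\}$. Considering $R\leq4$ and $R>4$ separately gives $2u_1+\sigma\leq2$.

It remains to bound $\Sigma$. Insert the bound on $\omega_2$ from Lemma \ref{hbounds}(iii), and use $2c(a_\ast-a)a\leq\frac2{27}(\rho-1)$ and $Q(1)(\rho-1)\leq\delta$. This gives
\begin{align*}
\tfrac34\Sigma&\leq Q(1)\Big\{a\big[c(1-\gamma)(2-T)+\gamma R(3-2cy)\big]-\ell\big[\gamma R(3+2ca+c\ell)-\gamma c\big]\Big\}+\tfrac2{27}\delta\\
&\leq Q(1)\Big\{\Gamma-(1-T)\ell(3+2ca+c\ell)+\gamma\Omega\Big\}+\tfrac2{27}\delta,
\end{align*}
where we substituted $\gamma R=1-T+\gamma T$, dropped nonpositive terms, and put
\[
\Omega=a\big(3T-c(2-T)\big)+\ell(c-3T).
\]
If $T>1/2$, then $\ell=0$ and $\Omega\leq1$. Lemma \ref{numerical} gives $\frac34\Sigma\leq\frac43(1-\delta)+(\frac34+\frac2{27})\delta\leq\frac43$, so $\Sigma<15/8$.

Let $T\leq1/2$. Then $\Omega\leq0$, since it is affine in $\ell\in[0,a]$ and nonpositive at both ends. Put $L=(1-T)\ell\in[0,z^2/3]$. As $2(1-T)a\geq z$ and $c\geq\frac43(1-T)$,
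\[
(1-T)\ell(3+2ca+c\ell)\geq L\big(3+\tfrac43(z+L)\big)\geq z^2+\tfrac49z^3+\tfrac4{27}z^4-\tfrac{47}9\big(\tfrac13z^2-L\big).
\]
The last step holds because the middle expression has slope at most $47/9$ in $L$ on $[0,z^2/3]$. The sequence $z^k/(k+1)$ is convex, so
\[
\frac{z^2}3-\frac{z^k}{k+1}\leq(k-2)\Big(\frac{z^2}3-\frac{z^3}4\Big)\leq\frac{64}{729}(k-2),\qquad k\geq2.
\]
Average this with the weights \eqref{weights}, and apply Lemma \ref{Qlemma} to the convex function $(k-2)_+(k-\rho)$. Its mean under the geometric law is $\delta^2\rho(\rho+1)$, so
\[
Q(1)\big(\tfrac13z^2-L\big)\leq\tfrac{64}{729}\,\delta(\rho+1)\leq\tfrac{64}{729}\cdot\tfrac{11}4\,\delta.
\]
Lemma \ref{numerical} now yields
\[
\tfrac34\Sigma\leq\tfrac75(1-\delta)+\big(\tfrac{47}9\cdot\tfrac{64}{729}\cdot\tfrac{11}4+\tfrac2{27}\big)\delta\leq\tfrac75(1-\delta)+1.34\,\delta\leq\tfrac75.
\]
Thus $\Sigma\leq28/15<15/8$, which completes the proof of \eqref{goal}.
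\end{proof}

\begin{proof}[Proof of Theorem \ref{OutwardThm}]
Let $\zeta_k=r(\chi_0-\chi_k)=\mu-r\chi_k$. By \eqref{chi}, this sequence is nondecreasing and concave, and $0=\zeta_0\leq\zeta_k\leq\mu$. Its mean under $Q$ is $\zeta=\mu-rH/A$. By \eqref{constraint} and \eqref{speed}, the function in \eqref{defU} is
\[
U=(1-\beta\zeta)\Psi,\qquad\Psi:=\frac1{\beta\rho-1}>0.
\]
Let primes now denote derivatives in $\beta$. Then $(\beta\zeta)'=\zeta+\dot\zeta$ and $(\beta\zeta)''=\lambda(\ddot\zeta+\dot\zeta)$, and likewise for $\rho$. Therefore
\begin{align*}
\Psi''&=\Psi^3\big[2(\rho+\dot\rho)^2-(\rho-\lambda)(\ddot\rho+\dot\rho)\big],\\
U''&=(1-\beta\zeta)\Psi''+\Psi^2\big[2(\rho+\dot\rho)(\zeta+\dot\zeta)-(\rho-\lambda)(\ddot\zeta+\dot\zeta)\big].
\end{align*}
Lemma \ref{key} for the sequence $k\mapsto k$ gives $\Psi''>0$, and $1-\beta\zeta\geq1-\beta\mu>0$. The last bracket is positive by Lemma \ref{key} if $\zeta_1>0$. If $\zeta_1=0$, then all $\zeta_k$ vanish and so does the bracket. Hence $U''>0$.
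\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Continuous differentiability is part of Lemma \ref{regularity}. Since $(1-v)/(2v)=U/(1-\mu\beta)$, the derivative $\partial_\beta v$ has the sign opposite to that of
\[
\mathcal N(\beta):=(1-\mu\beta)U'(\beta)+\mu U(\beta).
\]
Under \eqref{condition}, $f''/f'$ is the reciprocal of a positive, nondecreasing, concave function. So Theorem \ref{InwardThm} applies, and $\mathcal N<0$ on $(1/m,1]$. By Theorem \ref{OutwardThm}, $\mathcal N'=(1-\mu\beta)U''>0$ on $(1,\beta_c)$. On this interval $1\leq h_k\leq2$ for $k\geq2$, so \eqref{constraint} and \eqref{speed} show that $v\to0$ as $\beta\uparrow\beta_c$. Hence $\mathcal N$ takes positive values. Being continuous, it has exactly one zero $\beta_\ast$, which lies in $(1,\beta_c)$, and it changes sign there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Suppose first that $Z$ is a finite sum of independent Bernoulli variables. Then $f$ is a polynomial with only negative roots, and by Rolle's theorem so is each nonconstant derivative. Hence
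\[
\frac{f^{(k)}(x)}{f^{(k+1)}(x)}=\Big(\sum_i\frac1{x+b_i}\Big)^{-1}
\]
for some $b_i>0$. This function is nondecreasing and concave on $[0,1]$. In general $f(x)=e^{c(x-1)}\prod_i(1-p_i+p_ix)$ with $c\geq0$, $p_i<1$ and $\sum p_i<\infty$. This is a locally uniform limit on $\mathbb C$ of generating functions of the first kind. All derivatives converge, so \eqref{condition} passes to the limit and Theorem \ref{MainThm} applies. Finally, the percolation cluster of the root of the $d$-ary tree is a Galton-Watson tree with binomial offspring law of parameters $d$ and $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aidekon} E. A\"{i}d\'{e}kon, Speed of the biased random walk on a Galton-Watson tree, \emph{Probab. Theory Related Fields} 159 (2014), 597--617.

\bibitem{BarmaDhar} M. Barma and D. Dhar, Directed diffusion in a percolation network, \emph{J. Phys. C} 16 (1983), 1451--1458.

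\bibitem{BF} G. Ben Arous and A. Fribergh, Biased random walks on random graphs, arXiv:1406.5076.

\bibitem{BFS} G. Ben Arous, A. Fribergh and V. Sidoravicius, Lyons-Pemantle-Peres monotonicity problem for high biases, \emph{Comm. Pure Appl. Math.} 67 (2014), 519--530.

\bibitem{BT} A. Bowditch and Y. Tokushige, Differentiability of the speed of biased random walks on Galton-Watson trees, \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 17 (2020), 609--642.

\bibitem{Lin} S. Lin, Harmonic measure for biased random walk in a supercritical Galton-Watson tree, \emph{Bernoulli} 25 (2019), 3652--3672.

\bibitem{Lyons} R. Lyons, Random walks and percolation on trees, \emph{Ann. Probab.} 18 (1990), 931--958.

\bibitem{LPP} R. Lyons, R. Pemantle and Y. Peres, Biased random walks on Galton-Watson trees, \emph{Probab. Theory Related Fields} 106 (1996), 249--264.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

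\bibitem{MK} M. Mandarapu and S. Kunkunuru, A computer-assisted proof of speed monotonicity for the biased random walk on a Galton-Watson tree beyond the known range, arXiv:2609.29894.

\bibitem{MSZ} B. Mehrdad, S. Sen and L. Zhu, The speed of a biased walk on a Galton-Watson tree without leaves is monotonic with respect to progeny distributions for high values of bias, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015), 304--318.

\bibitem{Rousselin} P. Rousselin, Invariant measures, Hausdorff dimension and dimension drop of some harmonic measures on Galton-Watson trees, arXiv:1708.06965.

\bibitem{Schwarzfischer} F. Schwarzfischer, A proof of the Lyons-Pemantle-Peres monotonicity conjecture for high offspring laws, arXiv:2611.25882.

\bibitem{SWX} H. Song, L. Wang and K. Xiang, Monotonicity of the speed for biased random walk on Galton-Watson tree, arXiv:1610.08151.

\end{thebibliography}

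\end{document}
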